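\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Sharp Hessian estimate]{The sharp exponential rate in the Hessian estimate for the sigma-2 equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Hessian of any smooth solution to the sigma-2 equation, in any
dimension, by the exponential of a multiple of its Lipschitz norm. We also find
the threshold for the multiple: its square is the first Dirichlet eigenvalue of
the unit ball in one dimension less. The proof rests on an isoperimetric
inequality for the linearized operator, and on the fact that exponentially large
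Hessians concentrate along hyperplanes. Earlier estimates in general dimension
either assumed some convexity or came without a rate.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the growth rate of the interior Hessian bound for the
quadratic Hessian equation
\begin{equation}\label{eq}
\sigma_2(D^2u)=\sum_{1\le i<j\le n}\lambda_i\lambda_j
=\frac12\left[(\Delta u)^2-|D^2u|^2\right]=1,
\end{equation}
where $n\ge2$ and $\lambda_1\ge\dots\ge\lambda_n$ are the eigenvalues of $D^2u$.
Let $B_1'$ be the unit ball of $\R^{n-1}$, and set
\[
\alpha_n=\inf\left\{\|D\phi\|_{L^2}/\|\phi\|_{L^2}:\
0\le\phi\in C_c^\infty(B_1'),\ \phi\not\equiv0\right\}.
\]
Thus $\alpha_n^2$ is the first Dirichlet eigenvalue of $B_1'$. For instance,
$\alpha_2=\pi/2$, $\alpha_3=2.4048\ldots$, and $\alpha_4=\pi$.

\begin{thm}\label{thm:Hess}
Let $u$ be a smooth solution to \eqref{eq} on $B_R(0)\subset\R^n$. Then for
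every $\alpha>\alpha_n$,
\[
|D^2u(0)|\le C(n,\alpha)\exp\left[\alpha\,\|Du\|_{L^\infty(B_R(0))}/R\right].
\]
\end{thm}

\begin{thm}\label{thm:sharp}
Let $0<\alpha<\alpha_n$. For every large $M$ there is a smooth solution to
\eqref{eq} on $B_1(0)\subset\R^n$ with $|Du|\le M$ and
$|D^2u(0)|\ge c(n,\alpha)e^{\alpha M}$, where $c(n,\alpha)>0$.
\end{thm}

Together, the two theorems say that
\[
\lim_{M\to\infty}\frac1M\ln\sup\left\{|D^2u(0)|:\ \sigma_2(D^2u)=1
\text{ and }|Du|\le M\text{ in }B_1\right\}=\alpha_n.
\]
Combining Theorem \ref{thm:Hess} with Trudinger's gradient estimate
$\|Du\|_{L^\infty(B_R)}\le C(n)\|u\|_{L^\infty(B_{2R})}/R$ from \cite{T}, we
also obtain, for solutions on $B_{2R}(0)$,
\[
|D^2u(0)|\le C(n)\exp\left[C(n)\|u\|_{L^\infty(B_{2R}(0))}/R^2\right].
\]

Interior Hessian bounds for \eqref{eq} begin with Heinz \cite{H} in the plane.
There the bound is known to be the exponential of a linear function of the
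gradient, and this order is optimal; see \cite{WY1,MS}. In dimension three,
Warren and Yuan \cite{WY2} obtained the bound $C\exp[C\|Du\|_\infty^3/R^3]$, and
Wang and Yuan \cite{WaY} lowered the cube to a square. In general dimension,
estimates under conditions close to convexity are due to Guan and Qiu \cite{GQ}
and to McGonagle, Song, and Yuan \cite{MSY}. Our starting point is the theorem
of Shankar and Yuan \cite{SY1}, which gives
$C(n,K)\exp[C(n,K)\|Du\|_\infty^2/R^2]$ when $D^2u\ge-KI$. They later proved an
implicit estimate for all solutions in dimension four \cite{SY2}.

The closest work is that of Li and Wu \cite{LW}, who recently bounded the
Hessian by a constant $C(n,\|u\|_\infty)$ in all dimensions, with no convexity
assumption. Estimates for H\"older right hand sides \cite{CZZ} and for the
scalar curvature equation \cite{QY} followed. No rate is stated in \cite{LW},
and the constants chosen there lead to the exponential of a high power of
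$\|u\|_\infty$. To our knowledge, a linear exponent is new in every dimension
$n\ge3$, as is the threshold $\alpha_n$.

We take the following reduction from Li and Wu. Let $v$ have the same boundary
values as $u$ and a smaller constant right hand side. By a Pogorelov estimate as
in Chou and Wang \cite{CW}, it suffices to bound $v-u$ from below, and $v-u$ is
a positive supersolution of the equation linearized at $v$. This use of
\cite{CW} had been advocated by Mooney \cite{M1,M2}. Li and Wu propagate a lower
bound along a chain of small balls with a barrier. We use instead the divergence
structure and the Jacobi inequality for $w=-\ln(v-u)$, in the integral tradition
of \cite{BDM,WY2,SY1}.

Section \ref{sec:prelim} contains the tools. Proposition \ref{prop:Pog} is a
Pogorelov estimate with any power larger than one. Proposition \ref{prop:iso} is
an isoperimetric inequality for the measure $(1+\Delta v)\,dx$. It does the job
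of the minimal surface structure in \cite{WY2} and of the Legendre-Lewy
transform in \cite{SY1}, and already gives a linear exponent with effective
constants. The constant $\alpha_n$ appears in Proposition \ref{prop:sharp}. As
the gradient bound $M$ tends to infinity, the part of $D^2v/M$ carried by the
set $\{w\gtrsim M\}$ converges to the Hessian of a convex function, which can
bend only along entire hyperplane sections of the ball. Testing the Jacobi
inequality near such a section produces the Rayleigh quotient of $B_1'$. The
theorems are proved in Sections \ref{sec:Hess} and \ref{sec:example}.

Our constant $C(n,\alpha)$ comes from compactness when $\alpha$ is near
$\alpha_n$, and we do not decide the endpoint case $\alpha=\alpha_n$.

\section{Preliminaries}\label{sec:prelim}

A smooth function is \emph{admissible} if its Hessian lies in the convex cone of
symmetric matrices
\[
\Gamma=\{A:\tr A>|A|\}=\{A:\sigma_1(A)>0,\ \sigma_2(A)>0\}.
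\]
The closure $\overline\Gamma$ contains the nonnegative matrices. Since
$\sigma_2$ is a Lorentzian quadratic form, the reverse Cauchy-Schwarz and
triangle inequalities hold for $A,B\in\overline\Gamma$:
\begin{equation}\label{reverse}
\begin{gathered}
\tr A\,\tr B-\langle A,B\rangle\ge2\sqrt{\sigma_2(A)\sigma_2(B)},\\
\sqrt{\sigma_2(A+B)}\ge\sqrt{\sigma_2(A)}+\sqrt{\sigma_2(B)}.
\end{gathered}
\end{equation}
The second one implies the comparison principle for functions with Hessians in
$\overline\Gamma$. The only outside result on the equation that the proofs need
is the theorem of Caffarelli, Nirenberg, and Spruck \cite{CNS}: given a constant
$c>0$ and smooth data on $\partial B_1$, the Dirichlet problem for
$\sigma_2(D^2v)=c$ has an admissible solution $v\in C^\infty(\overline{B_1})$.

The linearized operator at an admissible function $v$ is
\[
\Delta_F=\sum_{i,j}F_{ij}\partial_{ij}=\sum_{i,j}\partial_i(F_{ij}\partial_j),
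\qquad F=\Delta v\,I-D^2v .
\]
Let $\lambda_i$ now denote the eigenvalues of $D^2v$, so that
$|\lambda_i|<\sigma_1=\Delta v$. The eigenvalues $f_i=\sigma_1-\lambda_i$ of $F$
satisfy $f_i(\sigma_1+\lambda_i)=2\sigma_2+\sum_{j\ne i}\lambda_j^2$. Hence
\begin{equation}\label{ellip}
\frac{1}{\sigma_1}\Big(\sigma_2+\frac12\sum_{j\ne i}\lambda_j^2\Big)
\le f_i\le2\sigma_1 .
\end{equation}
We write $\nabla_F\varphi=F^{1/2}D\varphi$, and set
\[
N=\max\{0,-\lambda_n\},\qquad V=\sum_if_i\lambda_i^2 .
\]
Then $F\le(\Delta v+N)I$. The last and the first terms of $V$ give,
respectively,
\begin{equation}\label{V}
V\ge N^3,\qquad V\ge\sigma_2\sigma_1/n^2 .
\end{equation}
If $\sigma_2(D^2v)$ is constant, then $\Delta_FDv=0$, so
\begin{equation}\label{grad}
\Delta_F|Dv|^2=2V .
\end{equation}
In particular $|Dv|$ attains its maximum on the boundary.

\subsection{Jacobi inequality and Pogorelov estimate}

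The estimate of \cite{CW} has the power $\beta=4$ below. We need $\beta$ close
to $1$, and polynomial dependence on the gradient.

\begin{prop}\label{prop:Pog}
Let $u,v\in C^\infty(\overline{B_1})$ be admissible, with $\sigma_2(D^2u)=1$ and
$|Du|,|Dv|\le M$. Suppose that $h=v-u$ vanishes on $\partial B_1$ and that
$0<h\le1$ in $B_1$. Then for every $\beta>1$,
\[
h^\beta\Delta u\le C(n,\beta)M^2\quad\text{in }B_1 .
\]
\end{prop}

\begin{proof}
In this proof $F$, $\lambda_i$, and $V$ refer to $u$. We compute at a point
where $D^2u$ is diagonal.

\textit{Step 1. Jacobi inequality for the trace.} This is a version of the
almost Jacobi inequality of \cite{SY2}. Set $S=\Delta u$, $b=\ln S$, and
$t_i=\lambda_i/S$, so that $\sum t_i^2<1$. Differentiating \eqref{eq} once and
twice gives
\[
S_i=\sum_jt_ju_{jji},\qquad \Delta_FS=|D^3u|^2-|DS|^2 .
\]
By the Cauchy-Schwarz inequality,
\[
S_i^2\le\frac{1+2t_i^2}{3}\Big(u_{iii}^2+3\sum_{j\ne i}u_{jji}^2\Big).
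\]
The sum over $i$ of the expressions in parentheses is at most $|D^3u|^2$.
Therefore $\Delta_FS\ge\sum_i\frac{2(1-t_i^2)}{1+2t_i^2}S_i^2$. Since
$f_i=(1-t_i)S$, we obtain
\begin{equation}\label{traceJac}
\Delta_Fb\ge\sum_i\gamma(t_i)f_ib_i^2,\qquad
\gamma(t)=\frac{2(1+t)}{1+2t^2}-1 .
\end{equation}
Note that $\gamma(0)=1$, and $\gamma\ge-1$ on $[-1,1]$.

\textit{Step 2. Maximum principle.} Let $0<a\le M^{-2}$. The function
$b+\beta\ln h+\frac a2|Du|^2$ has an interior maximum. By \eqref{reverse},
$\Delta_Fh\ge-2$. So at the maximum point, \eqref{grad} and \eqref{traceJac}
give
\begin{gather}
b_i+\beta h_i/h+a\lambda_iu_i=0,\label{first}\\
0\ge aV-\frac{2\beta}{h}+\sum_if_iX_i,\qquad
X_i=\gamma(t_i)b_i^2-\beta\frac{h_i^2}{h^2}.\label{second}
\end{gather}
As $1/\beta<2/(1+\beta)<1$, we can fix $t_*=t_*(\beta)>0$ with
$\gamma\ge2/(1+\beta)$ on $[-t_*,t_*]$. If $|t_i|\le t_*$, we eliminate $h_i$ by
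\eqref{first}:
\[
X_i\ge\frac{2}{1+\beta}b_i^2-\frac1\beta(b_i+a\lambda_iu_i)^2
\ge-Ca^2M^2\lambda_i^2 .
\]
If $|t_i|>t_*$, we eliminate $b_i$ instead:
\[
X_i\ge-\frac{CM^2}{h^2}-2a^2M^2\lambda_i^2
\ge-C\Big(\frac{M^2}{h^2S^2}+a^2M^2\Big)\lambda_i^2 .
\]
Here $C=C(\beta)\ge1$. Choosing $a=1/(2CM^2)$, we get from \eqref{second}
\[
\Big(\frac a2-\frac{CM^2}{h^2S^2}\Big)V\le\frac{2\beta}{h}.
\]
Either $CM^2/(hS)^2\ge a/4$, or else $aS/(4n^2)\le2\beta/h$ by \eqref{V}. In
both cases $hS\le C(n,\beta)M^2$ at the maximum point. Since $h\le1$ and
$a|Du|^2\le1$, the proposition follows.
\end{proof}

\subsection{Isoperimetric inequality}

For the rest of this section we assume that
\begin{equation}\label{normal}
v\in C^\infty(\overline{B_1})\text{ is admissible},\qquad
\sigma_2(D^2v)=\e^2,\qquad |Dv|\le1,
\end{equation}
for a constant $0<\e\le1$. The quantities $F$, $N$, and $V$ refer to $v$, and
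\[
d\mu=(1+\Delta v)\,dx .
\]
No constant below depends on $\e$. Since
$1+\Delta v=\operatorname{div}(x/n+Dv)$, we have $\mu(B_1)\le C(n)$, and
\begin{equation}\label{Poincare}
\int\varphi\,d\mu\le2\int|D\varphi|\,dx\qquad\text{for }\varphi\in C_c^\infty(B_1).
\end{equation}
Testing \eqref{grad} with $\varphi^2$ gives
$\int\varphi^2V\le2(\int\varphi^2V)^{1/2}(\int|\nabla_F\varphi|^2)^{1/2}$. By
\eqref{V},
\begin{equation}\label{N3}
\int\varphi^2N^3\,dx\le4\int|\nabla_F\varphi|^2\,dx .
\end{equation}
This integral bound on the negative eigenvalues is our substitute for
semiconvexity.

\begin{prop}[Isoperimetric inequality]\label{prop:iso}
Let $E\Subset B_1$ be an open set with smooth boundary and outer unit normal
$\nu$. Then
\[
\mu(E)\le C(n)P^{\frac{2n}{2n-1}},\qquad\text{where}\quad
P=\int_{\partial E}(1+|F\nu|)\,d\mathcal H^{n-1}+\int_EN^3\,dx .
\]
\end{prop}

\begin{proof}
We combine a monotonicity formula with a covering, as in \cite{MiS}, and choose
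the balls as in the boxing inequality \cite{G}. Assume $E\neq\emptyset$. Let
$\cP$ be the measure of total mass $P$ given by
\[
\cP(A)=\int_{A\cap\partial E}(1+|F\nu|)\,d\mathcal H^{n-1}+\int_{A\cap E}N^3\,dx .
\]
Set $\kappa=P^{1/(2n-1)}$ and $\rho=\kappa^2$, so that $P=\kappa\rho^{n-1}$. Fix
$y\in E$, and let $m(r)=\int_{E\cap B_r(y)}\Delta v\,dx$. The divergence
theorem, on $E$ and on the convex set $B_1\cap B_r(y)$, shows that
\begin{equation}\label{mass}
m(r)\le P,\qquad m(r)\le Cr^{n-1}.
\end{equation}
We claim that there is a radius $r=r(y)$, bounded independently of $y$, with
\begin{equation}\label{goodball}
m(5r)\le C\kappa\,\cP(B_r(y)).
\end{equation}

If $\kappa\,\cP(B_r(y))>r^{n-1}$ for some $r$, then $r^{n-1}<\kappa P$, and
\eqref{goodball} follows from \eqref{mass}. So assume that
\begin{equation}\label{sparse}
\cP(B_r(y))\le r^{n-1}/\kappa\qquad\text{for all }r>0 .
\end{equation}
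The vector field $F(x)(x-y)$ has divergence $(n-1)\Delta v$. Integrating over
$E\cap B_r(y)$ and using $F\le(\Delta v+N)I$, we find for almost every $r$
\[
(n-1)m(r)\le rm'(r)+r\int_{E\cap\partial B_r(y)}N\,d\mathcal H^{n-1}
+r\,\cP(B_r(y)).
\]
Divide by $r^n$ and integrate. For $r\le\rho$ this yields
\[
\frac{m(r)}{r^{n-1}}\le\frac{P}{\rho^{n-1}}
+\int_{E\cap B_\rho(y)}\frac{N\,dx}{|x-y|^{n-1}}+\frac\rho\kappa .
\]
The first and last terms on the right equal $\kappa$. By H\"older's inequality
and \eqref{sparse}, $\int_{E\cap B_s(y)}N\,dx\le C\kappa^{-1/3}s^{n-1/3}$.
Summing over dyadic annuli bounds the middle term by
$C\kappa^{-1/3}\rho^{2/3}=C\kappa$. Thus $m(r)\le C\kappa r^{n-1}$ for
$r\le\rho$. The same holds for $r\ge\rho$, because $m\le P$.

Now choose $r\in(0,2)$ with $|E\cap B_r(y)|=\frac12|B_r|$. The relative
isoperimetric inequality in a ball gives $\cP(B_r(y))\ge c(n)r^{n-1}$, and
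\eqref{goodball} follows.

By the Vitali covering lemma and \eqref{goodball},
$\int_E\Delta v\,dx\le C\kappa P=CP^{2n/(2n-1)}$. Finally,
$|E|\le C\min\{1,P^{n/(n-1)}\}\le CP^{2n/(2n-1)}$.
\end{proof}

\begin{prop}\label{prop:cap}
For $0\le\varphi\in C_c^\infty(B_1)$,
\[
\mu(\{\varphi\ge1\})\le C(n)\,\cE(\varphi)^{\frac{2n}{2n-1}},\qquad
\text{where}\quad
\cE(\varphi)=\int\Big(|\nabla_F\varphi|^2+\frac{|D\varphi|^2}{1+\Delta v}\Big)dx .
\]
\end{prop}

\begin{proof}
Inequality \eqref{Poincare} for $\varphi^2$ and the Cauchy-Schwarz inequality
give $\int\varphi^2d\mu\le16\,\cE(\varphi)$. Since
$|FD\varphi|^2\le2\Delta v\,|\nabla_F\varphi|^2$, it follows that
\[
\int_{\{\varphi>1/2\}}\left(|D\varphi|+|FD\varphi|\right)dx
\le C\mu(\{\varphi>1/2\})^{1/2}\cE(\varphi)^{1/2}\le C\cE(\varphi).
\]
By the coarea formula and Sard's theorem, there is a regular value
$t\in(1/2,1)$ such that $E=\{\varphi>t\}$ satisfies
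$\int_{\partial E}(1+|F\nu|)\le C\cE(\varphi)$. Also
$\int_EN^3\le16\,\cE(\varphi)$ by \eqref{N3}. Now apply Proposition
\ref{prop:iso}.
\end{proof}

\subsection{Integral Jacobi inequality}

Let $w\ge0$ be smooth in $B_1$ and satisfy the Jacobi inequality
\begin{equation}\label{Jac}
\Delta_Fw\ge|\nabla_Fw|^2 .
\end{equation}
Let $0\le\varphi\in C_c^\infty(B_1)$. Test \eqref{Jac} with $\varphi^2G(w)$,
where $G\ge0$ is smooth and nondecreasing. Dropping the term with $G'$, we get
$\int\varphi^2G|\nabla_Fw|^2\le4\int G|\nabla_F\varphi|^2$. Letting $G$ increase
to the indicator function of $(t,\infty)$, we obtain for every $t\in\R$
\begin{equation}\label{energy}
\int_{\{w>t\}}\varphi^2|\nabla_Fw|^2\,dx\le4\int_{\{w>t\}}|\nabla_F\varphi|^2\,dx .
\end{equation}
For the sharp constant we need the exact identity
\begin{equation}\label{identity}
\int\varphi^2\left(\Delta_Fw-|\nabla_Fw|^2\right)dx
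+\int|\varphi\nabla_Fw+\nabla_F\varphi|^2\,dx=\int|\nabla_F\varphi|^2\,dx ,
\end{equation}
which is an integration by parts. By \eqref{ellip},
$\e|Y|\le\sqrt{\Delta v}\,|F^{1/2}Y|$ for every vector $Y$. Take
$Y=\varphi Dw+D\varphi$, multiply by $\varphi$, and use \eqref{identity}:
\begin{equation}\label{BV}
\int\varphi^2|D(\e w)|
\le\Big(\int\varphi^2\Delta v\Big)^{1/2}\Big(\int|\nabla_F\varphi|^2\Big)^{1/2}
+\e\int\varphi|D\varphi| .
\end{equation}

\subsection{Mean value inequality}

\begin{prop}\label{prop:mvi}
Assume \eqref{normal}, and let $w\ge0$ satisfy \eqref{Jac}. Given
$r,\delta\in(0,1)$, there is $c_0=c_0(n,r,\delta)>0$ such that for every $t$,
\begin{equation}\label{DG}
\mu(\{\e w>t\}\cap B_r)\le c_0\quad\Longrightarrow\quad \e w(0)\le t+\delta .
\end{equation}
Consequently,
\begin{equation}\label{mvi}
w(0)\le C(n)\Big(\frac1\e+\int_{B_{3/4}}w\,dx\Big).
\end{equation}
\end{prop}

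\begin{proof}
We use De Giorgi's iteration. For $j\ge0$ let
\[
t_j=t+(1-2^{-j})\delta,\qquad r_j=(1+2^{-j})r/2,\qquad
A_j=\{\e w>t_j\}\cap B_{r_j}.
\]
Take a cutoff $\eta\in C_c^\infty(B_{r_j})$ with $\eta=1$ on $B_{r_{j+1}}$ and
$|D\eta|\le C2^j/r$. Take a smooth $g:\R\to[0,1]$ with $g=0$ on
$(-\infty,t_j]$, $g=1$ on $[t_{j+1},\infty)$, and $|g'|\le C2^j/\delta$. Since
$\e\le1$ and $\e^2|Dw|^2\le\Delta v\,|\nabla_Fw|^2$, inequality \eqref{energy}
gives
\[
\cE\big(\eta\,g(\e w)\big)
\le C\int_{A_j}|D\eta|^2d\mu+\frac{C4^j}{\delta^2}\int_{A_j}\eta^2|\nabla_Fw|^2dx
\le\frac{C16^j}{r^2\delta^2}\,\mu(A_j).
\]
By Proposition \ref{prop:cap},
\[
\mu(A_{j+1})\le C\left[16^j(r\delta)^{-2}\mu(A_j)\right]^{\frac{2n}{2n-1}} .
\]
The power exceeds one, so $\mu(A_j)\to0$ if $\mu(A_0)\le c_0(n,r,\delta)$. Then
$\e w\le t+\delta$ in $B_{r/2}$, which proves \eqref{DG}.

Next take a cutoff $\eta\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. By
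\eqref{Poincare} and \eqref{BV},
\[
\int_{B_{1/2}}\e w\,d\mu\le2\int|D(\eta^2\e w)|\,dx\le C+C\e\int_{B_{3/4}}w\,dx .
\]
Chebyshev's inequality and \eqref{DG} with $r=\delta=1/2$ now give \eqref{mvi}.
\end{proof}

When the integral in \eqref{mvi} is of lower order, the coefficient of $1/\e$
can be identified.

\begin{prop}\label{prop:sharp}
Let $v_k$ satisfy \eqref{normal} with $\e=\e_k\to0$, and let $w_k\ge0$ satisfy
\eqref{Jac} for the operator linearized at $v_k$. If $W_k=\e_kw_k$ tends to $0$
in $L^1_{\mathrm{loc}}(B_1)$, then
\[
\limsup_{k\to\infty}W_k(0)\le\alpha_n .
\]
\end{prop}

\begin{proof}
We pass to subsequences freely, and omit the index $k$ from $F$, $N$, and $\mu$.
If the conclusion fails, there are $T$ and $\delta\in(0,1)$ with
\begin{equation}\label{contra}
T-\delta>\alpha_n,\qquad W_k(0)>T+2\delta\quad\text{for all }k .
\end{equation}
After subtracting constants, $v_k$ converges uniformly to a function $v_\infty$.
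We have $\int_{B_1}|D^2v_k|\le\int_{B_1}\Delta v_k\le C$. By \eqref{energy},
\eqref{BV}, and \eqref{N3}, on each compact set $K\subset B_1$,
\begin{equation}\label{bounds}
\int_K|\nabla_FW_k|^2\le C_K\e_k^2,\qquad \int_K|DW_k|\le C_K,\qquad
\int_KN^3\le C_K .
\end{equation}

\textit{Step 1. The concentrated part of the Hessian is a Hessian.}
Let $\chi:\R\to[0,1]$ be smooth, with bounded derivative and $\chi(0)=0$. Put
$\chi_k=\chi(W_k)$. Then $\chi_k\to0$ in $L^{3/2}_{\mathrm{loc}}$, so by
\eqref{bounds},
\begin{equation}\label{chiN}
\chi_kN\to0\quad\text{in }L^1_{\mathrm{loc}}(B_1).
\end{equation}
The fields $\chi_kD^2v_k$ converge weakly to a symmetric matrix of measures $A$.
Consider their curl,
\[
R_{ijl}=\partial_l(\chi_k\partial_{ij}v_k)-\partial_j(\chi_k\partial_{il}v_k)
=\partial_l\chi_k\,\partial_{ij}v_k-\partial_j\chi_k\,\partial_{il}v_k .
\]
At a point where $D^2v_k$ is diagonal, \eqref{ellip} gives
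\[
|R|^2=2\sum_l(\partial_l\chi_k)^2\sum_{i\ne l}\lambda_i^2
\le4\Delta v_k\,|\nabla_F\chi_k|^2 .
\]
By \eqref{bounds} and the Cauchy-Schwarz inequality,
\begin{equation}\label{curl}
R\to0\quad\text{in }L^1_{\mathrm{loc}}(B_1).
\end{equation}
So $A$ is symmetric and its rows are curl free. Hence $A=D^2\psi$ for a
distribution $\psi$ on $B_1$. By \eqref{chiN}, $A\ge0$, so $\psi$ is a convex
function. Moreover, $D^2(v_\infty-\psi)$ is the weak limit of
$(1-\chi_k)D^2v_k$, which takes values in the closed convex cone
$\overline\Gamma$. Therefore every mollification of $v_\infty-\psi$ has its
Hessian in $\overline\Gamma$.

\textit{Step 2. The limit bends only along hyperplanes.}
Suppose $\psi$ is not affine in any neighborhood of $0$, and let $\ell$ be a
supporting affine function at $0$. We claim that there is a hyperplane $H\ni0$
such that
\begin{equation}\label{leaf}
\psi=\ell\ \text{ on }H\cap B_1,\qquad \psi>\ell\ \text{ on one side of }H .
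\end{equation}
The convex set $Z=\{\psi=\ell\}$ does not have $0$ as an interior point. After a
rotation, $Z\subset\{x_1\le0\}$. Let $H=\{x_1=0\}$, and suppose that
$Z\cap H\ne B_1\cap H$. Then the convex set $Z\cap H$ contains a point
$y\in B_1$ of its boundary relative to $H$. After a further rotation,
$Z\cap H\subset\{x_2\le y_2\}$.

We now use a barrier in the spirit of \cite{M1}. Fix $B_r(y)\Subset B_1$, write
$z=x-y$, and let
\[
Q=Lz_1+rz_2+\tfrac12(z_1^2+z_2^2)-c\,(z_3^2+\dots+z_n^2),
\]
with $c=c(n)>0$ so small that $D^2Q\in\Gamma$. On $Z\cap H\cap\partial B_r(y)$
we have $z_1=0$ and $rz_2\le-z_2^2$, so $Q<0$. On the rest of the compact set
$Z\cap\partial B_r(y)$ we have $z_1<0$. Thus $Q<0$ on $Z\cap\partial B_r(y)$ if
$L$ is large. For small $s>0$, the function $\psi-\ell-sQ$ is then positive on
$\partial B_r(y)$, and it vanishes at $y$.

Let $U$ be a sufficiently fine mollification of $v_\infty-\psi+\ell$. For large
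$k$, the function $v_k-U-sQ$ is uniformly close to $\psi-\ell-sQ$, so it has an
interior minimum in $B_r(y)$. At that point $D^2v_k\ge D^2U+sD^2Q$, and
\eqref{reverse} gives $\e_k\ge s\sqrt{\sigma_2(D^2Q)}$. This is impossible for
large $k$, and \eqref{leaf} is proved.

\textit{Step 3. Choice of the hyperplane.}
Fix smooth functions $\chi,g:\R\to[0,1]$ with
\begin{align*}
\chi&=0\ \text{ on }(-\infty,T], & \chi&=1\ \text{ on }[T+\delta,\infty),\\
g&=0\ \text{ on }(-\infty,0], & g&=1\ \text{ on }[\delta,\infty).
\end{align*}
Let $\psi$ and $\tilde\psi$ be the convex functions that Step 1 associates with
$\chi$ and $g^2$. Step 1 applied to $g^2-\chi$ shows that $\tilde\psi-\psi$ is
convex as well.

If $\psi$ were affine in some ball $B_{2r}\subset B_1$, then
\[
\mu(\{W_k>T+\delta\}\cap B_r)\le\int_{B_r}\chi_k(1+\Delta v_k)\,dx\to0,
\]
and \eqref{DG} would contradict \eqref{contra}. So neither $\psi$ nor
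$\tilde\psi$ is affine near $0$. Let $H$ and $\tilde H$ be their hyperplanes
from Step 2. On $\tilde H\cap B_1$, the convex functions $\psi$ and
$\tilde\psi-\psi$ have an affine sum, so $\psi$ is affine there. Since
$\psi-\ell\ge0$ vanishes at $0$, it vanishes on $\tilde H\cap B_1$. By
\eqref{leaf}, $\tilde H=H$. We choose coordinates $x=(x_1,x')$ with
$H=\{x_1=0\}$.

Fix $0\le\phi\in C_c^\infty(B'_\rho)$ with $\rho<1$, and let $\tau>0$ be so
small that $[-\tau,\tau]\times\overline{B_\rho'}\subset B_1$. Using a
logarithmic cutoff, choose an even function $\zeta\in C_c^\infty(-\tau,\tau)$,
nonincreasing in $|x_1|$, such that
\begin{equation}\label{logcut}
\zeta=1\ \text{ on }[-2d,2d]\ \text{ for some }d>0,\qquad
\int|x_1|\,\zeta'(x_1)^2\,dx_1\le\tau .
\end{equation}
We will apply \eqref{BV} with the test function
\[
\varphi_k=\zeta(x_1)\,\phi(x')\,g(W_k).
\]

\textit{Step 4. Almost every normal line meets $\{W_k>T\}$.}
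Take $0\le\xi\in C_c^\infty(-d,d)$ with $\xi(0)>0$, and set
\[
p_k(x')=\int\xi(x_1)\,\chi_k\,\partial_{11}v_k\,dx_1 .
\]
For $l\ge2$,
\[
\partial_lp_k=\int\xi R_{11l}\,dx_1-\int\xi'\chi_k\,\partial_{1l}v_k\,dx_1 .
\]
By \eqref{curl}, $p_k$ is bounded in $W^{1,1}(B_\rho')$. So a subsequence
converges in $L^1$ and almost everywhere to the distributional limit
\[
p(x')=\int\xi''(x_1)\,\psi(x_1,x')\,dx_1 .
\]
By \eqref{leaf}, the nonnegative convex function $(\psi-\ell)(\cdot,x')$
vanishes at $0$ and is positive on one side. It is therefore not affine near
$0$, and $p(x')>0$ for every $x'\in B_\rho'$. Hence, for almost every $x'$ and
all large $k$, we have $W_k(\cdot,x')>T$ somewhere in $(-d,d)$.

Along a subsequence, also $W_k(\cdot,x')\to0$ in $L^1(-2d,2d)$ for almost every
$x'$. For large $k$, the function $W_k(\cdot,x')$ is then below $\delta$
somewhere in each of $(-2d,-d)$ and $(d,2d)$. So it crosses the interval
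$[\delta,T]$, on which $g=1$, at least twice. By Fatou's lemma,
\begin{equation}\label{lower}
\liminf_{k\to\infty}\int\varphi_k^2|DW_k|\,dx\ge2(T-\delta)\int\phi^2\,dx' .
\end{equation}

\textit{Step 5. The Rayleigh quotient.}
Here $C$ may depend on $\phi$ and $\tilde\psi$, but not on $k$ or on the small
number $\tau$. Since $|Dv_k|\le1$ and $\int|(\zeta^2)'|\,dx_1=2$, every
$0\le\Phi\in C_c^\infty(B_\rho')$ satisfies
\begin{equation}\label{jump}
\int\zeta^2\Phi\,\Delta v_k\,dx\le\int|D(\zeta^2\Phi)|\,dx
\le2\int\Phi\,dx'+2\tau\int|D\Phi|\,dx' .
\end{equation}
In particular, $\int\varphi_k^2\Delta v_k\le2\|\phi\|_{L^2}^2+C\tau$. Next,
\[
\nabla_F\varphi_k=g(W_k)\,\zeta\,\nabla_F\phi+g(W_k)\,\phi\,\nabla_F\zeta
+\zeta\phi\,g'(W_k)\nabla_FW_k .
\]
The third term tends to $0$ in $L^2$ by \eqref{bounds}. For the first, we use
$F\le(\Delta v_k+N)I$, then \eqref{chiN} for $g^2$, and \eqref{jump} with
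$\Phi=|D\phi|^2$:
\[
\limsup_{k\to\infty}\int g(W_k)^2\zeta^2|\nabla_F\phi|^2\,dx
\le2\|D\phi\|_{L^2}^2+C\tau .
\]
For the second, $|\nabla_F\zeta|^2=(\zeta')^2F_{11}=(\zeta')^2\Delta_{x'}v_k$.
Thus
\[
\lim_{k\to\infty}\int g(W_k)^2\phi^2|\nabla_F\zeta|^2\,dx
=\int(\zeta')^2\Big[\int\tilde\psi(x_1,x')\,\Delta_{x'}(\phi^2)\,dx'\Big]dx_1
\le C\tau .
\]
Indeed, $\tilde\psi$ is locally Lipschitz and is affine on $H\cap B_1$, so the
bracket is at most $C|x_1|$, and \eqref{logcut} applies. Finally,
$\e_k\int\varphi_k|D\varphi_k|\to0$ by \eqref{bounds}.

Inserting these estimates and \eqref{lower} in \eqref{BV}, we arrive at
\[
2(T-\delta)\|\phi\|_{L^2}^2
\le\left(\sqrt2\,\|\phi\|_{L^2}+C\sqrt\tau\right)
\left(\sqrt2\,\|D\phi\|_{L^2}+C\sqrt\tau\right).
\]
Let $\tau\to0$, and then take the infimum over $\phi$. We get
$T-\delta\le\alpha_n$, which contradicts \eqref{contra}.
\end{proof}

\section{Proof of Theorem \ref{thm:Hess}}\label{sec:Hess}

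By \eqref{eq}, $\Delta u$ never vanishes. Replacing $u$ by $-u$ if necessary, we
may assume that $u$ is admissible. By considering $u(rx)/r^2$ and letting
$r\uparrow R$, we may also assume that $R=1$ and
$u\in C^\infty(\overline{B_1})$. Let $M\ge2$ be any number with $|Du|\le M$ in
$B_1$.

\textit{Step 1. The comparison function.} Put $\theta=1-1/M$. Following
\cite{LW}, where the right hand side is $1/4$, let $v$ be the admissible
solution of
\[
\sigma_2(D^2v)=\theta^2\ \text{ in }B_1,\qquad v=u\ \text{ on }\partial B_1 .
\]
By \eqref{reverse}, $\sigma_2(D^2v+I/M)\ge1$. The comparison principle gives
\[
0\le h:=v-u\le\frac{1-|x|^2}{2M}.
\]
So $|Dv|\le M+1$ on $\partial B_1$, and hence in $B_1$ by \eqref{grad}. Thus
$v/(M+1)$ satisfies \eqref{normal} with $\e=\theta/(M+1)$. Let $\Delta_F$ be the
operator linearized at $v/(M+1)$. By \eqref{reverse},
\begin{equation}\label{super}
\Delta_Fh\le\frac{2\theta^2-2\theta}{M+1}=-\frac{2\e}{M}.
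\end{equation}
In particular $h$ has no interior minimum, so $h>0$ in $B_1$. Set $w=-\ln h>0$.
Proposition \ref{prop:Pog} gives, for every $\beta>1$,
\begin{equation}\label{reduce}
|D^2u(0)|\le\Delta u(0)\le C(n,\beta)M^2e^{\beta w(0)} .
\end{equation}

\textit{Step 2. The average of $w$ is of lower order.} By \eqref{super},
\[
\Delta_Fw-|\nabla_Fw|^2=-\frac{\Delta_Fh}{h}\ge\frac{2\e}{M}e^w .
\]
So $w$ satisfies \eqref{Jac}. Moreover, \eqref{identity} shows that
$\int_{B_\rho}e^w\,dx\le C(n,\rho)M^2$ for each $\rho<1$. By Jensen's
inequality,
\begin{equation}\label{average}
\int_{B_\rho}w\,dx\le C(n,\rho)\ln M .
\end{equation}

\textit{Step 3. Conclusion.} Fix $\alpha'\in(\alpha_n,\alpha)$. We claim that
there is $M_0=M_0(n,\alpha')\ge2$, independent of $u$, such that
\[
w(0)\le\alpha'M\qquad\text{whenever }M\ge M_0 .
\]
Otherwise there are solutions $u_k$ with gradient bounds $M_k\to\infty$ for
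which $w_k(0)>\alpha'M_k$. We have $\e_kM_k\to1$, and $\e_kw_k\to0$ in
$L^1_{\mathrm{loc}}(B_1)$ by \eqref{average}. Proposition \ref{prop:sharp} then
gives $\alpha'\le\alpha_n$, a contradiction.

Now take $M=M_0+\|Du\|_{L^\infty(B_1)}$, and choose $\beta>1$ with
$\beta\alpha'<\alpha$. By \eqref{reduce},
\[
|D^2u(0)|\le CM^2e^{\beta\alpha'M}
\le C(n,\alpha)\exp\left[\alpha\|Du\|_{L^\infty(B_1)}\right].
\]
This proves Theorem \ref{thm:Hess}.\qed

\begin{rem}
The linear exponent itself needs no compactness argument. Inequalities
\eqref{mvi} and \eqref{average} give $w(0)\le C(n)M$. Then \eqref{reduce} with
$\beta=2$ gives $|D^2u(0)|\le C(n)\exp[C(n)\|Du\|_{L^\infty(B_R)}/R]$, with
computable constants.
\end{rem}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:example}

We solve the Dirichlet problem with boundary values close to $M|x_1|$, and show
that the solution keeps an exponentially sharp crease.

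\textit{Step 1. A subsolution in a slab.} Fix $\alpha'\in(\alpha,\alpha_n)$. Let
$\phi(x')$ be the first Dirichlet eigenfunction of the ball of radius
$\alpha_n/\alpha'>1$ centered at $0\in\R^{n-1}$, with $\phi(0)=1$. Then
$-\Delta\phi=(\alpha')^2\phi$, and $\phi>0$ on $\overline{B_1'}$. For $0<a<1$
define
\begin{equation}\label{sub}
\underline u=\frac1\alpha\Big(x_1\sinh^{-1}\frac{x_1}{a\phi}-q\Big),\qquad
q=\sqrt{x_1^2+a^2\phi^2}.
\end{equation}
We compute
$\alpha D\underline u=\big(\sinh^{-1}\frac{x_1}{a\phi},\,-q\,D\phi/\phi\big)$
and
\[
\alpha D^2\underline u=\frac{Y\otimes Y}{q}-q\,\frac{D^2\phi}{\phi},\qquad
Y=\Big(1,\,-x_1\frac{D\phi}{\phi}\Big),
\]
where $D^2\phi$ is extended by a zero first row and column. Hence
$\Delta\underline u>0$, and in $B_1$,
\[
\alpha^2\sigma_2(D^2\underline u)
=(\alpha')^2|Y|^2-\frac{D^2\phi(Y,Y)}{\phi}
+q^2\sigma_2\Big(\frac{D^2\phi}{\phi}\Big)
=(\alpha')^2+O(x_1^2+a^2).
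\]
So there is $\tau=\tau(n,\alpha)\in(0,1)$ such that, for all $a\le\tau$, the
function $\underline u$ is admissible and $\sigma_2(D^2\underline u)\ge1$ in
$\Omega=B_1\cap\{|x_1|<\tau\}$. Also $\alpha\underline u\le|x_1|\ln(C_0/a)$ in
$\overline{B_1}$, for some $C_0=C_0(n,\alpha)$. For large $M$ we take
\[
a=C_0e^{-\alpha(M-1/\tau)},\qquad\text{so that}\qquad
\underline u\le(M-1/\tau)|x_1| .
\]

\textit{Step 2. The solution.} Let $\overline u=\sqrt{M^2x_1^2+a^2}$. This
function is convex, with $\sigma_2(D^2\overline u)=0$. Let $u$ be the admissible
solution to \eqref{eq} in $B_1$ with $u=\overline u$ on $\partial B_1$. By
comparison,
\[
\overline u-\tfrac12(1-|x|^2)\le u\le\overline u .
\]
It follows that $u(0)\le a$, and that $|Du|\le M+1$ on $\partial B_1$, hence in
$B_1$. It also follows that $u\ge\underline u$ on $\partial\Omega$, hence in
$\Omega$.

Choose $L=L(\alpha)$ with $L\sinh^{-1}L-\sqrt{L^2+1}\ge2\alpha$. For large $M$
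we have $La<\tau$, so $u(\pm Lae_1)\ge\underline u(\pm Lae_1)\ge2a$. Thus
\[
u(Lae_1)+u(-Lae_1)-2u(0)\ge2a,
\]
and at some point $x_0$ with $|x_0|\le La$,
\[
u_{11}(x_0)\ge\frac{2}{L^2a}=c(n,\alpha)e^{\alpha M}.
\]
Let $r=1-La$. The function $u(x_0+rx)/r^2$ solves \eqref{eq} in $B_1$, and its
Hessian at the origin is $D^2u(x_0)$. Its gradient is at most $(M+1)/r\le M+2$
for large $M$. Replacing $M$ by $M-2$ proves Theorem \ref{thm:sharp}.\qed

\begin{rem}
Formula \eqref{sub} is modeled on a planar example. With $\alpha=1$ and
$\phi=\cos x_2$, it is the partial Legendre transform of the harmonic function
$a\cosh p\cos x_2$; compare \cite{MS}. By the computation in Step 1, it is then
an exact convex solution to \eqref{eq} in $B_1\subset\R^n$, with
$|D\underline u|\le\ln(1/a)+C$ and $\underline u_{11}(0)=1/a$. So the first
power of $\|Du\|_{L^\infty}$ in the exponent cannot be lowered even for convex
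solutions.
\end{rem}

\end{document}
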